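\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{re}[thm]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\NN{{\mathbb N}}
\def\cX{{\mathcal X}}
\def\cL{{\mathcal L}}
\def\eps{\varepsilon}
\def\hu{\widehat u}
\def\hv{\widehat v}
\def\tr{\operatorname{tr}}
\def\spn{\operatorname{span}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Needlets on arbitrary compact sets]
{Interpolating needlets and polynomial bases on arbitrary compact sets}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Localized interpolating polynomials (needlets) are constructed on an arbitrary
compact set $K$ in $\RR^d$ or $\CC^d$. It is shown that polynomials of degree $n$
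interpolate at $(1-\eps)\dim\Pi_n(K)$ nodes with a Lebesgue constant bounded in terms of
$d$ and $\eps$ only. This solves Bernstein's interpolation problem on every compact set.
For $K\subset\RR^d$ the needlets lead to a polynomial Schauder basis of $C(K)$
whose degrees have the least possible order of growth.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to construct well localized polynomials on a compact set
about which nothing is assumed, and to apply them to two classical problems of
uniform approximation.

Both problems originate in Faber's theorem \cite{Faber}. On $[-1,1]$ no Lagrange
interpolation process converges uniformly for every continuous function, and
$C[-1,1]$ has no Schauder basis of polynomials $p_1,p_2,\dots$ with $\deg p_k=k-1$.
\emph{Bernstein's problem} asks whether convergence can be restored by keeping the number of
nodes an arbitrarily small proportion below the dimension.
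On the interval it can \cite{Bern, Erdos, EKS}.
\emph{Ul'yanov's problem} \cite{Ul} asks how slowly the degrees in a polynomial basis can grow.
On the circle and the interval they can grow linearly \cite{Boch, Priv2}.
In fact they can stay within a factor $1+\eps$ of the trivial lower bound
\cite{Priv2, LS, KPS}, but not within a factor $1+o(1)$ \cite{Priv1}.

We study these problems on an arbitrary compact set $K$.
Let $\Pi_n(K)$ be the space of restrictions to $K$ of the polynomials of total degree $\le n$,
and set
$$
h(n):=\dim\Pi_n(K).
$$
Our first main result (Theorem~\ref{thm:interp}) concerns $K\subset\RR^d$ or $K\subset\CC^d$.
For every $n$ and $0<\eps<1$ it provides a set $\cX\subset K$ and polynomials
$\ell_\xi\in\Pi_n(K)$, $\xi\in\cX$, such that
\begin{equation}\label{intro-1}
\#\cX\ge(1-\eps)h(n),\qquad
\ell_\xi(\eta)=\delta_{\xi,\eta}\ \ (\eta\in\cX),\qquad
\max_{x\in K}\sum_{\xi\in\cX}|\ell_\xi(x)|\le c(d)\,\eps^{-d/2-1}.
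\end{equation}
Thus Bernstein's problem has an affirmative answer on every compact set
(Corollary~\ref{cor:Bernstein}).
Our second main result (Theorem~\ref{thm:basis}) states that for every infinite compact
$K\subset\RR^d$ the space $C(K)$ has a Schauder basis of polynomials $\{p_k\}_{k\ge1}$ with
\begin{equation}\label{intro-2}
h(\deg p_k)\le c(d)\,k,\qquad k\ge1.
\end{equation}
Any basis obeys $\max_{i\le k}h(\deg p_i)\ge k$, so (\ref{intro-2}) determines the order
of growth in Ul'yanov's problem for every such $K$. For instance,
$\deg p_k\le c(d)k^{1/d}$ if $K$ does not lie in an algebraic hypersurface,
and $\deg p_k\le ck$ on every infinite compact subset of the line.
We do not determine the best constant: whether $c(d)$ in (\ref{intro-2}) can be
replaced by $1+\eps$ for large $k$ is left open.

Away from the interval, interpolation at nearly critical density has been obtained for
special geometries. These include quasidisks \cite{APV}, the sphere and other
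homogeneous manifolds \cite{MO, OP}, and positive line bundles \cite{LO}.
Necessary density conditions on smooth convex domains are given in \cite{AMO}.
On a general compact set, Fekete points give the bound $h(n)$ for the Lebesgue constant;
see \cite{BBCL}. Fast decreasing polynomials on all convex bodies are constructed in
\cite{DP}, where they serve for the dual problem of norming sets.
Polynomial bases and Lebesgue constants on certain very thin subsets of $\RR$ are studied in
\cite{Ob, GP}. We know of no earlier result of type (\ref{intro-1}) or (\ref{intro-2})
that covers all compact sets, even for $d=1$.

Our method comes from the needlet construction of Kerkyacharian, Petrushev, Picard, and Xu
\cite{KPPX}. There a reproducing kernel is localized by smoothing its spectral cut-off,
the new kernel is sampled at the nodes of a positive cubature formula, and the
resulting functions are arranged in levels of geometrically increasing degree.
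A general compact set carries no distinguished orthogonal expansion.
On the circle, however, the product of the Dirichlet kernels of orders $m$ and $n-m$ is a
multiple of a de la Vall\'ee Poussin kernel. Multiplying two reproducing kernels is
therefore a way of smoothing the cut-off, and it makes sense on any set.
We work with kernels
\begin{equation}\label{intro-kernel}
\Lambda(x,y):=\sum_{i}u_i(x)\overline{u_i(y)}\cdot\sum_{j}v_j(x)\overline{v_j(y)},
\end{equation}
where $\{u_i\}$ and $\{v_j\}$ are bases of $\Pi_m(K)$ and $\Pi_{n-m}(K)$, and $m$ is of order $\eps n$.
The central point is that the two bases and a cubature formula can be chosen
together so that $\Lambda$ is localized (Proposition~\ref{prop:cubature}).
Since no metric is available, we measure localization by $\ell^p$ norms over the nodes.
The case $p=1$ gives (\ref{intro-1}). The case $p=1/2$ allows us to control the interaction
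of different levels, which in \cite{KPPX} is limited by orthogonality,
and this leads to (\ref{intro-2}).

The paper is arranged as follows. In \S\ref{sec:background} we gather the facts
about polynomials and bases that we use. The localized kernels are introduced in
\S\ref{sec:kernels}, and Bernstein's problem is solved in \S\ref{sec:interp}.
The multilevel needlet system is built in \S\ref{sec:needlets} and turned into a basis
in \S\ref{sec:bases}. The longer proofs for Sections~\ref{sec:background}--\ref{sec:kernels}
are placed in \S\ref{sec:proofs1}, and those for Sections~\ref{sec:needlets}--\ref{sec:bases}
in \S\ref{sec:proofs2}.

We use the following notation. The field $\FF$ is $\RR$ or $\CC$, and $K\subset\FF^d$ is
nonempty and compact. Functions take values in $\FF$, polynomials on $\CC^d$ are holomorphic,
and $\|f\|:=\max_K|f|$. The degree of a polynomial on $K$ is the least $n$ for which it lies in $\Pi_n(K)$.
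For vectors, $\ip{a}{b}:=\sum_ia_i\overline{b_i}$,
$|a|:=\ip{a}{a}^{1/2}$, and $\widehat a:=a/|a|$. For self-adjoint matrices,
$A\preceq B$ ($A\prec B$) means that $B-A$ is positive semidefinite (definite).
By $c(d)$ we denote positive constants, not always the same, which depend only on $d$.

\section{Background: Polynomial spaces and bases}\label{sec:background}

For nonempty $T\subset\FF^d$ let $h_T(n):=\dim\Pi_n(T)$, so that $h=h_K$.
Clearly $h_T(n)\to\infty$ if $T$ is infinite. We will need the following weak form of
Macaulay's classical bound on Hilbert functions. A short proof is included in \S\ref{sec:proofs1}.

\begin{lem}\label{lem:Hilbert}
For every nonempty $T\subset\FF^d$ and $0\le m\le n$,
\begin{equation}\label{Hilbert}
h_T(n)\le\Big(\frac{n+1}{m+1}\Big)^dh_T(m).
\end{equation}
\end{lem}

We will also use the Rado--Horn theorem \cite{Horn, Rado}.

\begin{lem}\label{lem:RH}
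Let $\kappa\in\NN$. A finite family of vectors can be split into $\kappa$ linearly independent,
possibly empty, subfamilies if and only if $\#J\le\kappa\dim\spn J$ for each subfamily $J$.
\end{lem}

Finally, we record three facts about Banach spaces.

\begin{lem}\label{lem:Banach}
$(a)$ A sequence of nonzero vectors $x_i$ with dense span is a Schauder basis if and only if
there is a constant $C$ such that $\|\sum_{i\le k}a_ix_i\|\le C\|\sum_{i\le l}a_ix_i\|$
for all $k\le l$ and all scalars $a_i$.

$(b)$ If a Banach space has a basis, then each of its dense subspaces contains a basis of the space.

$(c)$ If $X$ is separable and $X^*$ is isomorphic to a complemented subspace of $C(K)^*$,
then $X$ has a finite or infinite basis.
\end{lem}

For (a) and (b) see \cite[Propositions 1.a.3 and 1.a.9]{LT}.
In (c), $C(K)^*$ is an $L^1$ space. Hence $X^*$ is an $\cL_1$ space and $X$ is an
$\cL_\infty$ space, by Lindenstrauss and Rosenthal \cite[Theorem III]{LR}.
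Every separable $\cL_\infty$ space has a basis, by Johnson, Rosenthal, and Zippin
\cite[Theorem 5.1]{JRZ}.

\section{Localized kernels associated with a compact set}\label{sec:kernels}

\subsection{The setting}
Let $U$ and $V$ be subspaces of $C(K)$ of finite dimensions $r,s\ge1$.
We assume that $1\in U$ and that for some $\kappa\in\NN$
\begin{equation}\label{rank}
\dim V|_T\le\kappa\dim U|_T\quad\mbox{for all finite } T\subset K.
\end{equation}
Bases of $U$ and $V$ will be regarded as maps $u:K\to\FF^r$ and $v:K\to\FF^s$.
The kernel (\ref{intro-kernel}) then reads $\Lambda(x,y)=\ip{u(x)}{u(y)}\ip{v(x)}{v(y)}$.

\subsection{Cubature formula and localization}

\begin{prop}\label{prop:cubature}
There exist bases $u$ of $U$ and $v$ of $V$, a finite set $Z\subset K$, and
weights $c_z>0$, $z\in Z$, such that
\begin{equation}\label{normalization}
|u(x)||v(x)|\le1\quad(x\in K),\qquad |u(z)||v(z)|=1\quad(z\in Z),
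\end{equation}
and
\begin{equation}\label{cubature}
\sum_{z\in Z}c_z\,\hv(z)\hv(z)^*=I,\qquad
\sum_{z\in Z}c_z\,\hu(z)\hu(z)^*\preceq(\kappa+1)I.
\end{equation}
\end{prop}

The identity in (\ref{cubature}) is a positive cubature formula, with weights $c_z|v(z)|^{-2}$,
for the inner product on $V$ in which $v$ is orthonormal.
By the Cauchy--Schwarz inequality, (\ref{normalization})--(\ref{cubature}) give
\begin{equation}\label{L1}
\Lambda(z,z)=1\quad(z\in Z),\qquad
\sum_{z\in Z}c_z|\Lambda(x,z)|\le(\kappa+1)^{1/2}\quad(x\in K).
\end{equation}
Since $\sum_zc_z=s$, this is a localization estimate. It plays the role of the $L^1$ bound in
\cite[Proposition 3.3]{KPPX}.

If $U$ consists of the constants and the inequality in (\ref{cubature}) is dropped,
Proposition~\ref{prop:cubature} becomes the theorem of John \cite{John} and Kiefer--Wolfowitz \cite{KW}.
That inequality is a relative of Forster's theorem on radial isotropic position \cite{For}.
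Our proof, given in \S\ref{sec:proofs1}, combines the two variational arguments.

\subsection{Selection of nodes}
To pass from (\ref{L1}) to interpolation we need almost $s$ nodes at which the vectors $\hv(z)$
are well conditioned, while an upper bound is retained for the vectors $\hu(z)$.

\begin{lem}\label{lem:select}
Let $Z$ be finite, and let $a_z\in\FF^s$, $b_z\in\FF^r\setminus\{0\}$, $c_z>0$ satisfy
$\sum_zc_za_za_z^*=I$ and $\sum_zc_zb_zb_z^*\preceq\lambda I$.
If $1\le k<s$, then there exist $z_1,\dots,z_k\in Z$ and $t_1,\dots,t_k>0$ such that
\begin{equation}\label{select-1}
\Big|\sum_{i=1}^ky_it_i^{1/2}a_{z_i}\Big|^2\ge\frac{s-k}{2}\,|y|^2,\qquad y\in\FF^k,
\end{equation}
and
\begin{equation}\label{select-2}
\sum_{i=1}^kt_ib_{z_i}b_{z_i}^*\preceq\frac{2\lambda(r+k)(s+k)}{s-k}\,I.
\end{equation}
\end{lem}

The proof is in \S\ref{sec:proofs1}. It runs the restricted invertibility barrier of Spielman and
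Srivastava \cite{SS} on the first family and the upper barrier of Batson, Spielman, and
Srivastava \cite{BSS} on the second. The idea of using different families for the two barriers
is due to Boutsidis, Drineas, and Magdon-Ismail \cite{BDM}.

\section{Interpolation at nearly critical density}\label{sec:interp}

For $0<\eps<1$ we set
$$
C_\eps:=36\,(2d)^{d/2}\eps^{-d/2-1}.
$$
We state our first main result with a weight, which costs nothing, and with a set of
prescribed zeros, which will be needed in \S\ref{sec:needlets}.

\begin{thm}\label{thm:interp}
Let $K\subset\FF^d$ be compact, $\omega$ a positive continuous function on $K$,
$n\ge0$, and $0<\eps<1$. Let $Y\subset K$ be a possibly empty set with $\#Y\le h(n)/4$.
Then there exist a finite set $\cX\subset K\setminus Y$ and $\ell_\xi\in\Pi_n(K)$, $\xi\in\cX$, such that
\begin{equation}\label{interp-1}
\#\cX\ge(1-\eps)h(n)-\#Y,\qquad
\ell_\xi(\eta)=\delta_{\xi,\eta}\quad(\eta\in\cX\cup Y),
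\end{equation}
and
\begin{equation}\label{interp-2}
\sum_{\xi\in\cX}\frac{\omega(x)}{\omega(\xi)}|\ell_\xi(x)|\le C_\eps,\qquad x\in K.
\end{equation}
\end{thm}

\noindent
{\bf Proof.}
Set $m:=\lfloor\eps(n+1)/(2d)\rfloor\le n$ and
$$
U:=\Pi_m(K),\qquad V:=\{\omega P: P\in\Pi_{n-m}(K),\ P=0\mbox{ on }Y\}.
$$
By (\ref{Hilbert}), $h(n-m)\ge(1-\frac m{n+1})^dh(n)\ge(1-\eps/2)h(n)$. Hence the dimensions $r$ of $U$
and $s$ of $V$ obey
\begin{equation}\label{size-s}
s\ge(1-\eps/2)h(n)-\#Y\ge h(n)/4\ge r/4.
\end{equation}
Again by (\ref{Hilbert}), $\dim V|_T\le h_T(n)\le(2d/\eps)^dh_T(m)$ for nonempty $T\subset K$.
Thus (\ref{rank}) holds with $\kappa:=\lceil(2d/\eps)^d\rceil$, and $\kappa+1\le2(2d/\eps)^d$.

It suffices to find $k\ge(1-\eps/2)s$ points $\xi_i\in K$ and functions $g_i\in\omega\Pi_n(K)$
that vanish on $Y$ and satisfy $g_i(\xi_j)=\delta_{i,j}$ and $\sum_i|g_i|\le C_\eps$.
Indeed, we may then take $\ell_{\xi_i}:=\omega(\xi_i)g_i/\omega$, and the count in
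(\ref{interp-1}) follows from (\ref{size-s}).

If $s<4/\eps$, fix a basis of $V$ and choose $\xi_1,\dots,\xi_s$ to maximize
$|\det(v_i(\xi_j))|$. The corresponding Lagrange functions $g_i\in V$ are bounded by $1$,
so $\sum_i|g_i|\le s\le C_\eps$.

Now let $s\ge4/\eps$ and $k:=\lceil(1-\eps/2)s\rceil$, so that $s-k\ge\eps s/4$.
We take $u$, $v$, $Z$ from Proposition~\ref{prop:cubature} and apply Lemma~\ref{lem:select} with
$a_z=\hv(z)$, $b_z=\hu(z)$, $\lambda=\kappa+1$. Denote the selected points by $\xi_1,\dots,\xi_k$.
By (\ref{select-1}) the vectors $t_i^{1/2}\hv(\xi_i)$ are linearly independent.
Let $e_1,\dots,e_k$ be the dual basis in their span.
The orthogonal projection of $y\in\FF^s$ onto this span is $\sum_i\ip{y}{e_i}t_i^{1/2}\hv(\xi_i)$,
and therefore (\ref{select-1}) gives
\begin{equation}\label{dual}
\sum_{i=1}^k|\ip{y}{e_i}|^2\le\frac{2}{s-k}|y|^2.
\end{equation}
We define
$$
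g_i(x):=t_i^{1/2}\ip{u(x)}{\hu(\xi_i)}\ip{v(x)}{e_i}.
$$
Then $g_i\in\omega\Pi_n(K)$, $g_i=0$ on $Y$, and
$g_i(\xi_j)=|u(\xi_i)||v(\xi_i)|\delta_{i,j}=\delta_{i,j}$.
The Cauchy--Schwarz inequality, together with (\ref{select-2}), (\ref{dual}),
(\ref{normalization}), and (\ref{size-s}), yields
$$
\Big(\sum_{i=1}^k|g_i(x)|\Big)^2
\le\frac{4(\kappa+1)(r+k)(s+k)}{(s-k)^2}|u(x)|^2|v(x)|^2
\le\frac{640(\kappa+1)}{\eps^2}\le C_\eps^2.
\qed
$$

\smallskip

Write $E_n(f):=\min\{\|f-P\|:P\in\Pi_n(K)\}$. We can now answer Bernstein's question.

\begin{cor}\label{cor:Bernstein}
Let $K\subset\FF^d$ be compact and $0<\eps<1$. There exist sets $\cX_n\subset K$ with
$\#\cX_n\ge(1-\eps)h(n)$ such that for every $f\in C(K)$ there are $P_n\in\Pi_n(K)$ satisfying
$$
P_n=f\ \mbox{ on }\cX_n\qquad\mbox{and}\qquad\|f-P_n\|\le(1+C_\eps)E_n(f).
$$
In particular, if $K\subset\RR^d$, then $P_n\to f$ uniformly for every $f\in C(K)$.
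\end{cor}

\noindent
{\bf Proof.}
Apply Theorem~\ref{thm:interp} with $\omega=1$, $Y=\emptyset$. If $P$ is a best approximation to $f$
from $\Pi_n(K)$, take $P_n:=P+\sum_{\xi}(f-P)(\xi)\ell_\xi$.
$\qed$

\begin{re}
The constant $C_\eps$ must grow at least like $1/\eps$. Let $K$ consist of the points
$x_j=\cos\frac{j\pi}{n+1}$, $0\le j\le n+1$. Every $P\in\Pi_n(K)$ satisfies
$\sum_j(-1)^j\theta_jP(x_j)=0$, where $\theta_0=\theta_{n+1}=1/2$ and the other $\theta_j$ equal $1$.
If $P(x_j)=(-1)^j$ at $k$ nodes, then $k-1\le(n+2-k)\|P\|$.
Taking $k\ge(1-\eps)(n+1)$ and letting $n\to\infty$ gives the lower bound $(1-\eps)/\eps$.
\end{re}

\section{Construction of basis elements (Needlets)}\label{sec:needlets}

In this section and the next, $\FF=\RR$ and $K\subset\RR^d$ is compact and infinite.
We abbreviate $C_*:=C_{1/2}$.

\subsection{Two auxiliary constructions}
We first pass to nonnegative polynomials with faster decay. They resemble the
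peaked partitions of unity of Michael and Pe{\l}czy\'nski \cite{MP}.

\begin{lem}\label{lem:peak}
There is an integer $\nu=\nu(d)$ with the following property. If $n\ge1$, $Y\subset K$, and $\#Y\le h(n)/4$,
then there exist $\cX\subset K\setminus Y$ with $h(n)/2-\#Y\le\#\cX\le h(n)$ and nonnegative
$w_\xi\in\Pi_{\nu n}(K)$, $\xi\in\cX$, such that
\begin{equation}\label{peak}
w_\xi(\eta)=\delta_{\xi,\eta}\quad(\eta\in\cX\cup Y),\qquad
\sum_{\xi\in\cX}w_\xi\le\frac54,\qquad\sum_{\xi\in\cX}w_\xi^{1/2}\le C_*.
\end{equation}
\end{lem}

The next lemma supplies a polynomial cut-off which is concentrated where the needlets of
an earlier level are almost constant.

\begin{lem}\label{lem:cutoff}
There is $\delta_0=\delta_0(d)\in(0,1/24]$ with the following property.
Let $\{\psi_\eta\}\subset\Pi_D(K)$ be a finite family of nonnegative polynomials such that
$q:=\sum_\eta\psi_\eta\le3/2$ and $\sum_\eta\psi_\eta^{1/2}\le2C_*$.
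Then for any $\xi\in K$ and $0<\delta\le\delta_0$ there is a polynomial $G$ of degree at most $5\delta^{-7}D$
such that $G(\xi)=1$, $0\le G\le1+\delta$ on $K$, and
\begin{equation}\label{cutoff}
G(x)\sum_\eta|\psi_\eta(x)-\psi_\eta(\xi)|\le\delta\big(G(x)+q(x)\big),\qquad x\in K.
\end{equation}
\end{lem}

It is essential that the right-hand side of (\ref{cutoff}) has no constant term, since such a term
would accumulate over infinitely many levels. Both lemmas are proved in \S\ref{sec:proofs2}.

\subsection{Definition of needlets}
Set $\delta_t:=2^{-t}\delta_0$ for $t\ge1$, and fix an integer $L=L(d)$ so large that
\begin{equation}\label{def-L}
\sum_{t\ge1}10\,\delta_t^{-7}L^{-t}\le1.
\end{equation}
Let $n_0:=1$, and for $j\ge1$ let $n_j$ be the least integer such that
\begin{equation}\label{def-nj}
n_j\ge Ln_{j-1}\quad\mbox{and}\quad h(n_j)\ge8h(n_{j-1}).
\end{equation}
Either $n_j=Ln_{j-1}$ or $h(n_j-1)<8h(n_{j-1})$. In both cases (\ref{Hilbert}) gives
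\begin{equation}\label{growth}
h(n_j)\le c(d)\,h(n_{j-1}).
\end{equation}

We define by induction disjoint sets $\cX_j\subset K$, $j\ge0$, and nonnegative polynomials $\psi_\xi$,
$\xi\in\cX_j$, the \emph{needlets of level $j$}, with the following properties:
\begin{gather}
h(n_j)/3\le\#\cX_j\le h(n_j),\qquad\deg\psi_\xi\le2\nu n_j,\label{N1}\\
\psi_\xi(\eta)=\delta_{\xi,\eta},\qquad\eta\in\cX_0\cup\dots\cup\cX_j,\label{N2}\\
q_j:=\sum_{\xi\in\cX_j}\psi_\xi\le\frac32,\qquad\sum_{\xi\in\cX_j}\psi_\xi^{1/2}\le2C_*.\label{N3}
\end{gather}
Suppose that the levels $i<j$ have been defined, and put $Y:=\bigcup_{i<j}\cX_i$.
By (\ref{def-nj}) and (\ref{N1}), $\#Y\le h(n_j)/7$.
Lemma~\ref{lem:peak} with $n=n_j$ provides a set $\cX_j$ of the required size and polynomials $w_\xi$.
For $\xi\in\cX_j$ and $i<j$, let $G_{\xi,i}$ be the polynomial from Lemma~\ref{lem:cutoff}
for the family $\{\psi_\eta\}_{\eta\in\cX_i}$, the point $\xi$, and $\delta=\delta_{j-i}$. We set
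\begin{equation}\label{def-psi}
\psi_\xi:=w_\xi\prod_{i<j}G_{\xi,i},\qquad\xi\in\cX_j.
\end{equation}
By (\ref{def-L})--(\ref{def-nj}),
$\deg\psi_\xi\le\nu n_j+\sum_{t=1}^j10\,\delta_t^{-7}\nu n_{j-t}\le2\nu n_j$.
Property (\ref{N2}) is inherited from $w_\xi$.
Any product of distinct factors $G_{\xi,i}$ is at most $\prod_{t\ge1}(1+\delta_t)\le e^{1/24}<6/5$,
so (\ref{N3}) follows from (\ref{peak}). This completes the induction.

\medskip

\noindent
{\bf Localization across levels.}
For $x,y\in K$ put
$$
\rho_i(x,y):=\sum_{\eta\in\cX_i}|\psi_\eta(x)-\psi_\eta(y)|.
$$
We multiply (\ref{cutoff}) for $G_{\xi,i}$ by the other factors in (\ref{def-psi}), whose product is at most
$\frac65w_\xi$, and sum over $\xi$. This gives
\begin{equation}\label{across}
\sum_{\xi\in\cX_j}\psi_\xi(x)\rho_i(x,\xi)\le\delta_{j-i}\Big(q_j(x)+\frac32q_i(x)\Big),
\qquad x\in K,\quad i<j.
\end{equation}

\section{Polynomial bases in $C(K)$}\label{sec:bases}

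\subsection{Needlet interpolation}
We enumerate $\bigcup_j\cX_j$ level by level as $\xi_1,\xi_2,\dots$ and write $\psi_k:=\psi_{\xi_k}$.
By (\ref{N2}), $\psi_k(\xi_i)=\delta_{k,i}$ for $i\le k$.
Hence for $f\in C(K)$ there is a unique $S_kf\in\spn\{\psi_1,\dots,\psi_k\}$ that agrees with
$f$ at $\xi_1,\dots,\xi_k$. The operators $S_k$ are projections, and $S_kS_l=S_{\min\{k,l\}}$.

\begin{thm}\label{thm:Newton}
For all $k\ge1$ we have $h(\deg\psi_k)\le c(d)k$ and
$$
\|S_kf\|\le29\|f\|,\qquad f\in C(K).
$$
\end{thm}

\noindent
{\bf Proof.}
If $\psi_k$ has level $j\ge1$, then $k>\#\cX_{j-1}\ge h(n_{j-1})/3$, while
$h(\deg\psi_k)\le(2\nu)^dh(n_j)$ by (\ref{N1}) and (\ref{Hilbert}).
The first claim now follows from (\ref{growth}). On level $0$ we simply have
$h(\deg\psi_k)\le(2\nu+1)^d$.

Let $\|f\|\le1$. Define $g_{-1}:=0$ and
$$
g_j:=g_{j-1}+\sum_{\xi\in\cX_j}b_\xi\psi_\xi,\qquad b_\xi:=f(\xi)-g_{j-1}(\xi)\quad(\xi\in\cX_j).
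$$
By (\ref{N2}), if $\psi_k$ has level $j$, then $S_kf$ is the sum of $g_{j-1}$ and those terms $b_\xi\psi_\xi$
of level $j$ whose index is at most $k$.
Define also $\tau_{-1}:=0$ and
$$
\tau_j:=q_j+\frac12\tau_{j-1}=\sum_{i\le j}2^{i-j}q_i\le3.
$$
We claim that
\begin{equation}\label{Lyapunov}
|g_j(x)|+\tau_j(x)\le11,\qquad x\in K,\quad j\ge-1.
\end{equation}
This is trivial for $j=-1$. Let $j\ge0$ and assume (\ref{Lyapunov}) for all smaller indices.
Then $|b_\eta|\le12$ on the levels $0,\dots,j$, and therefore
$|g_{j-1}(x)-g_{j-1}(\xi)|\le12\sum_{i<j}\rho_i(x,\xi)$. We write
$$
g_j(x)=\big(1-q_j(x)\big)g_{j-1}(x)+\sum_{\xi\in\cX_j}f(\xi)\psi_\xi(x)
+\sum_{\xi\in\cX_j}\psi_\xi(x)\big(g_{j-1}(x)-g_{j-1}(\xi)\big).
$$
The middle sum is at most $q_j$ in absolute value.
By (\ref{across}) and $12\delta_0\le1/2$, the last sum is bounded by
$$
\frac12\sum_{t=1}^j2^{-t}\Big(q_j+\frac32q_{j-t}\Big)\le\frac12q_j+\frac12\tau_{j-1}.
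$$
Moreover, $|1-q_j|\le1-q_j/3$ because $0\le q_j\le3/2$.
Adding $\tau_j=q_j+\tau_{j-1}/2$ and using $\tau_{j-1}\le3$, we obtain
\begin{align*}
|g_j|+\tau_j
&\le\Big(1-\frac{q_j}3\Big)|g_{j-1}|+\tau_{j-1}+\frac52q_j\\
&\le\Big(1-\frac{q_j}3\Big)\big(|g_{j-1}|+\tau_{j-1}\big)+\frac72q_j
\le11-\frac{11}3q_j+\frac72q_j\le11.
\end{align*}
This proves (\ref{Lyapunov}). Consequently, $\|S_kf\|\le11+12\cdot\frac32=29$.
$\qed$

\subsection{Completion to a basis}
The needlets need not span a dense subspace of $C(K)$. The missing directions can, however,
be inserted as sparsely as we wish. This is a three-space argument of a familiar kind, and we
give it in \S\ref{sec:proofs2}.

\begin{lem}\label{lem:complete}
There exist a possibly finite or empty sequence of polynomials $f_1,f_2,\dots$ and integers
$\bar k_1,\bar k_2,\dots$ with the following property. Suppose that $1\le k_1<k_2<\cdots$ and $k_m\ge\bar k_m$.
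If, for each $m$, the polynomial $f_m-S_{k_m}f_m$ is inserted into $\{\psi_k\}$ immediately after $\psi_{k_m}$,
then the resulting sequence is a Schauder basis of $C(K)$.
\end{lem}

We now come to our second main result.

\begin{thm}\label{thm:basis}
For every infinite compact set $K\subset\RR^d$, the space $C(K)$ has a Schauder basis
of polynomials $\{p_k\}_{k\ge1}$ such that
$$
\dim\Pi_{\deg p_k}(K)\le c(d)\,k,\qquad k\ge1.
$$
If $K$ is not contained in an algebraic hypersurface, then $\deg p_k\le c(d)k^{1/d}$.
\end{thm}

\noindent
{\bf Proof.}
In Lemma~\ref{lem:complete} we choose $k_m$ so that, in addition, $k_m\ge h(\deg f_m)$.
In the resulting basis $\psi_k$ has position at least $k$, so Theorem~\ref{thm:Newton} gives the
required bound for it. The polynomial $f_m-S_{k_m}f_m$ has position greater than $k_m$,
and it is a linear combination of $f_m,\psi_1,\dots,\psi_{k_m}$.
Hence its degree $n$ satisfies $h(n)\le c(d)k_m$.
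Finally, if no nonzero polynomial vanishes on $K$, then $h(n)=\binom{n+d}{d}\ge n^d/d!$.
$\qed$

\begin{re}
For $K\subset\RR^d$ the process in Corollary~\ref{cor:Bernstein} can be made linear if only
convergence is required. Let $B_nf$ be the longest partial sum of the expansion of $f$ in $\{p_k\}$
that involves only basis elements of degree $\le n$. With the nodes of Corollary~\ref{cor:Bernstein},
the polynomial $B_nf+\sum_\xi(f-B_nf)(\xi)\ell_\xi$ interpolates $f$, depends linearly on $f$,
and converges to $f$ uniformly.
\end{re}

\section{Proofs for Sections \ref{sec:background}--\ref{sec:kernels}}\label{sec:proofs1}

\noindent
{\bf Proof of Lemma~\ref{lem:Hilbert}.}
Order the monomials by degree, and lexicographically within each degree.
Let $O\subset\NN_0^d$ be the set of those $\alpha$ for which $x^\alpha$ is not, on $T$, a linear combination of earlier monomials.
Then $h_T(n)=\#\{\alpha\in O:\alpha_1+\dots+\alpha_d\le n\}$.
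Multiplication by a variable preserves the order, so decreasing a positive coordinate of an element
of $O$ gives another element of $O$. Let
$$
H_n:=\{(\beta_0,\beta_1,\dots,\beta_d)\in\NN_0\times O:\beta_0+\dots+\beta_d=n\},
$$
so that $\#H_n=h_T(n)$. If $\beta\in H_n$ and $\beta_i>0$, then decreasing $\beta_i$ by one gives an
element $\gamma\in H_{n-1}$, and the pair $(\gamma,i)$ determines $\beta$. Therefore, for $n\ge1$,
$$
nh_T(n)=\sum_{\beta\in H_n}\sum_{i=0}^d\beta_i
\le\sum_{\gamma\in H_{n-1}}\sum_{i=0}^d(\gamma_i+1)=(n+d)h_T(n-1).
$$
Since $1+d/n\le(1+1/n)^d$, the sequence $h_T(n)/(n+1)^d$ is nonincreasing.
$\qed$

\medskip

\noindent
{\bf Proof of Proposition~\ref{prop:cubature}.}
Fix bases $u^\circ$ of $U$ and $v^\circ$ of $V$. For positive definite matrices $A$ and $B$
of orders $r$ and $s$, write
$$
a(x):=\ip{Au^\circ(x)}{u^\circ(x)},\qquad b(x):=\ip{Bv^\circ(x)}{v^\circ(x)}.
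$$
We call $(A,B)$ admissible if $A\preceq I$ and $ab\le1$ on $K$.
Admissible pairs exist, and among them we maximize
$$
J(A,B):=(\kappa+1)\log\det A+\log\det B.
$$

{\em Step 1: The maximum is attained.}
Choose $x_1,\dots,x_s\in K$ so that the vectors $v^\circ(x_i)$ are linearly independent.
In this step $c>0$ denotes constants that do not depend on $(A,B)$.
Hadamard's inequality for Gram matrices gives $\prod_ib(x_i)\ge c\det B$.

For $T\subset\{x_1,\dots,x_s\}$, condition (\ref{rank}) gives
$\#T=\dim V|_T\le\kappa\dim\spn u^\circ(T)$.
By Lemma~\ref{lem:RH} the points $x_i$ split into $\kappa$ classes, on each of which the
vectors $u^\circ(x_i)$ are independent. Let $M$ be the matrix whose columns are the vectors of one class $T$.
The eigenvalues of $A$ are at most $1$. By eigenvalue interlacing, the compression of $A$ to any subspace
therefore has determinant at least $\det A$. Hence
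$$
\prod_{x\in T}a(x)\ge\det(M^*AM)\ge\det(M^*M)\det A.
$$
For an empty class we use $1\ge\det A$ instead. Multiplying these estimates, we find
$$
1\ge\prod_{i=1}^sa(x_i)b(x_i)\ge c(\det A)^\kappa\det B,
\quad\mbox{that is,}\quad\det A\ge c\,e^{J(A,B)}.
$$
Consider the admissible pairs with $J\ge J_0$, where $J_0$ is some value of $J$.
For them $\det A\ge c$, and hence $cI\preceq A\preceq I$.
As $1\in U$, the map $u^\circ$ has no zeros, so $a(x_i)\ge c$.
It follows that the numbers $b(x_i)$ are bounded, and so is $B$. Finally, $\det B\ge e^{J_0}$.
Thus these pairs form a compact set of positive definite pairs, and $J$ attains its maximum.

\smallskip

{\em Step 2: The cubature formula.}
For a maximizer $(A,B)$ put $u:=A^{1/2}u^\circ$ and $v:=B^{1/2}v^\circ$. Then $|u||v|\le1$ on $K$.
The compact set $Z_0:=\{x\in K:|u(x)||v(x)|=1\}$ is nonempty, since otherwise $B$ could be enlarged.
In the real space of pairs of self-adjoint matrices consider the closed convex set
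$$
\Gamma:=\operatorname{conv}\big\{\big(\hu(z)\hu(z)^*,\hv(z)\hv(z)^*\big):z\in Z_0\big\}+\{(W,0):W\succeq0\}.
$$
The proposition amounts to the inclusion $s^{-1}((\kappa+1)I,I)\in\Gamma$.

Suppose that this inclusion fails. By the separation theorem there are self-adjoint $H_1,H_2$ and $\gamma\in\RR$ such that
$$
\tr(H_1W_1)+\tr(H_2W_2)>\gamma>s^{-1}\big((\kappa+1)\tr H_1+\tr H_2\big),\qquad(W_1,W_2)\in\Gamma.
$$
Since $W\succeq0$ is arbitrary, $H_1\succeq0$. Since $\tr W_2=1$ on $\Gamma$, we may replace $H_2$ by $H_2-\gamma I$
and assume $\gamma=0$. For $t>0$ set
$$
A_t:=A^{1/2}e^{-tH_1}A^{1/2}\preceq I,\qquad B_t:=B^{1/2}e^{-tH_2}B^{1/2}.
$$
For this pair the product $ab$ equals
$\phi(x,t):=\ip{e^{-tH_1}u(x)}{u(x)}\ip{e^{-tH_2}v(x)}{v(x)}$, and
$$
\partial_t\phi(z,0)=-\ip{H_1\hu(z)}{\hu(z)}-\ip{H_2\hv(z)}{\hv(z)}<0,\qquad z\in Z_0.
$$
By compactness, $\partial_t\phi(x,t)<0$ for all small $t$ and all $x$ in an open neighborhood of $Z_0$.
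Outside this neighborhood $\phi(\cdot,0)$ is bounded away from $1$.
Hence $(A_t,B_t)$ is admissible for small $t>0$. However,
$$
J(A_t,B_t)=J(A,B)-t\big((\kappa+1)\tr H_1+\tr H_2\big)>J(A,B),
$$
which is a contradiction.
$\qed$

\medskip

\noindent
{\bf Proof of Lemma~\ref{lem:select}.}
Set
$$
\gamma:=\frac{s-k}{s+k},\qquad\theta:=\frac{2\lambda}{\gamma},\qquad
l_j:=\frac{s+k}2-j,\qquad m_j:=(r+j)\theta.
$$
We choose the pairs $(z_j,t_j)$ one at a time so that, for $0\le j\le k$, the matrices
$A_j:=\sum_{i\le j}t_ia_{z_i}a_{z_i}^*$ and $B_j:=\sum_{i\le j}t_ib_{z_i}b_{z_i}^*$ satisfy:
\begin{enumerate}
\item[(i)] $A_j$ has rank $j$, its nonzero eigenvalues exceed $l_j$, and $\tr(l_jI-A_j)^{-1}\ge1+\gamma$;
\item[(ii)] $B_j\prec m_jI$ and $\tr(m_jI-B_j)^{-1}\le1/\theta$.
\end{enumerate}
For $j=k$, (ii) gives (\ref{select-2}). Also (i) gives (\ref{select-1}), because the eigenvalues of the
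Gram matrix of the vectors $t_i^{1/2}a_{z_i}$ are the nonzero eigenvalues of $A_k$.

For $j=0$ both conditions hold, with equality in the trace bounds. Assume them for some $j<k$.
Write $l:=l_j$ and $l':=l_{j+1}=l-1>0$, and let $\mu_1,\dots,\mu_j$ be the nonzero eigenvalues of $A_j$.
Put $M:=(l'I-A_j)^{-1}$ and
$$
\Delta:=\tr M-\tr(lI-A_j)^{-1}=\frac{s-j}{ll'}+\sum_{i=1}^j\frac1{(\mu_i-l)(\mu_i-l')}.
$$
Since $s-j\ge l$, we have $\Delta\ge1/l'$. Moreover,
$$
\tr M^2=\frac{s-j}{(l')^2}+\sum_{i=1}^j\frac1{(\mu_i-l')^2}\le\frac l{l'}\Delta=\Big(1+\frac1{l'}\Big)\Delta.
$$
Hence the numbers $\alpha_z:=\ip{Ma_z}{a_z}-|Ma_z|^2/\Delta$ obey
\begin{equation}\label{sum-alpha}
\sum_zc_z\alpha_z=\tr M-\frac{\tr M^2}{\Delta}\ge1+\gamma+\Delta-1-\frac1{l'}\ge\gamma.
\end{equation}
Next put $N:=(m_{j+1}I-B_j)^{-1}$ and
$$
\Delta':=\tr(m_jI-B_j)^{-1}-\tr N=\theta\tr\big((m_jI-B_j)^{-1}N\big)\ge\theta\tr N^2.
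$$
The positive numbers $\beta_z:=\ip{Nb_z}{b_z}+|Nb_z|^2/\Delta'$ obey
\begin{equation}\label{sum-beta}
\sum_zc_z\beta_z\le\lambda\Big(\tr N+\frac{\tr N^2}{\Delta'}\Big)\le\frac{2\lambda}\theta=\gamma.
\end{equation}
By (\ref{sum-alpha})--(\ref{sum-beta}) there is $z$ with $0<\beta_z\le\alpha_z$.
We take $z_{j+1}:=z$ and $t_{j+1}=t:=1/\beta_z$, and write $a:=a_z$, $b:=b_z$. Note that $a\ne0$.

We have $\ip{Ma}{a}-1/t\ge|Ma|^2/\Delta>0$, and therefore
$$
\frac{\det(l'I-A_{j+1})}{\det(l'I-A_j)}=1-t\ip{Ma}{a}<0.
$$
Thus the number of eigenvalues of $A_{j+1}$ exceeding $l'$ differs in parity from $j$.
This number is at least $j$, since $A_{j+1}\succeq A_j$, and at most the rank of $A_{j+1}$, which is at most $j+1$.
So it equals $j+1$. By the Sherman--Morrison formula,
$$
\tr(l'I-A_{j+1})^{-1}=\tr M-\frac{|Ma|^2}{\ip{Ma}{a}-1/t}\ge\tr M-\Delta\ge1+\gamma.
$$
This is (i) for $j+1$. Likewise $1/t-\ip{Nb}{b}=|Nb|^2/\Delta'>0$, whence $B_{j+1}\prec m_{j+1}I$ and
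$$
\tr(m_{j+1}I-B_{j+1})^{-1}=\tr N+\frac{|Nb|^2}{1/t-\ip{Nb}{b}}=\tr N+\Delta'\le\frac1\theta.
$$
This is (ii) for $j+1$.
$\qed$

\section{Proofs for Sections \ref{sec:needlets}--\ref{sec:bases}}\label{sec:proofs2}

\noindent
{\bf Proof of Lemma~\ref{lem:peak}.}
Take $\cX$ and $\ell_\xi$ from Theorem~\ref{thm:interp} with $\omega=1$ and $\eps=1/2$.
The $\ell_\xi$ are linearly independent, so $\#\cX\le h(n)$. Put
$$
r_\xi(x)^2:=\sum_{\eta\in\cX}\big(\ell_\eta(x)-\delta_{\xi,\eta}\big)^2\le(C_*+1)^2,\qquad
w_\xi:=\ell_\xi^2\Big(1-\frac{r_\xi^2}{(C_*+1)^2}\Big)^a,
$$
where $r_\xi\ge0$ and the integer $a=a(d)$ is so large that
$$
C_*^2\Big(1-\frac1{100(C_*+1)^2}\Big)^a\le\frac4{100}.
$$
Then $\deg w_\xi\le\nu n$ with $\nu:=2a+2$. Also $0\le w_\xi\le\ell_\xi^2$ and $w_\xi(\xi)=1$.
This gives the first and third relations in (\ref{peak}).

Fix $x\in K$. The number $r_\xi(x)$ is the distance from the vector $(\ell_\eta(x))_\eta$ to the
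coordinate vector with index $\xi$. Hence $r_\xi(x)<1/10$ for at most one $\xi$, and for that $\xi$ we have
$w_\xi(x)\le(11/10)^2$. By the choice of $a$, the remaining terms $w_\xi(x)$ add up to at most $4/100$.
Therefore $\sum_\xi w_\xi(x)\le5/4$.
$\qed$

\medskip

\noindent
{\bf Proof of Lemma~\ref{lem:cutoff}.}
Write $y_\eta:=|\psi_\eta(x)-\psi_\eta(\xi)|$ and
$$
\rho(x):=\sum_\eta y_\eta\le3,\qquad\sigma(x):=\sum_\eta y_\eta^2\le9.
$$
The function $\sigma$ is a polynomial of degree $\le2D$. By H\"older's inequality,
$$
\rho^3=\Big(\sum_\eta y_\eta^{1/3}y_\eta^{2/3}\Big)^3\le\Big(\sum_\eta y_\eta^{1/2}\Big)^2\sigma\le16C_*^2\sigma.
$$
Let $g:=(1-\sigma/9)^{\lceil\delta^{-7}\rceil}$. Then $\deg g\le4\delta^{-7}D$, $g(\xi)=1$, and
$$
0\le g\le\exp(-c_*\delta^{-7}\rho^3),\qquad c_*:=(144C_*^2)^{-1}.
$$
We fix $\delta_0\in(0,1/24]$ so that $\exp(-c_*/(8\delta))\le\delta^2/6$ for all $0<\delta\le\delta_0$. Then
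\begin{equation}\label{g-small}
g(x)\le\delta^2/6\quad\mbox{whenever}\quad\rho(x)\ge\delta^2/2.
\end{equation}

{\em Case 1:} $q(\xi)\le\delta/2$. We take $G:=g$.
If $\rho(x)\le\delta$, then (\ref{cutoff}) is clear.
If $\rho(x)>\delta$, then $\rho(x)\le q(x)+q(\xi)\le q(x)+\rho(x)/2$.
Hence $\rho(x)\le2q(x)$, and (\ref{g-small}) gives $G(x)\rho(x)\le\delta q(x)$.

\smallskip

{\em Case 2:} $q(\xi)>\delta/2$. We take $G:=gq/q(\xi)$, which has degree at most $5\delta^{-7}D$.
If $\rho(x)<\delta^2/2$, then $G(x)\le1+\rho(x)/q(\xi)\le1+\delta$, and (\ref{cutoff}) is clear.
If $\rho(x)\ge\delta^2/2$, then $G(x)\le\delta q(x)/3\le1$ by (\ref{g-small}).
As $\rho\le3$, we again get $G(x)\rho(x)\le\delta q(x)$.
$\qed$

\medskip

\noindent
{\bf Proof of Lemma~\ref{lem:complete}.}
Let $E$ be the closed span of $\{\psi_k\}$, and let $Q:C(K)\to X:=C(K)/E$ be the quotient map.
By Theorem~\ref{thm:Newton}, $S_kf\to f$ for $f\in E$. Consequently,
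\begin{equation}\label{limsup}
\limsup_{k\to\infty}\|f-S_kf\|\le30\|Qf\|_X,\qquad f\in C(K).
\end{equation}

We first show that $X$ has a basis. Taking limits along a free ultrafilter, define a bounded operator $R$ on $C(K)^*$ by
$$
(R\mu)(f):=\mu(f)-\lim_k\mu(S_kf).
$$
Then $R\mu$ annihilates $E$, and $R\mu=\mu$ if $\mu$ annihilates $E$.
Thus $R$ is a projection onto $E^\perp$, which is isometric to $X^*$.
By Lemma~\ref{lem:Banach}(c), $X$ has a basis $\{y_m\}$.
By Lemma~\ref{lem:Banach}(b) and the Weierstrass theorem, we may assume that $y_m=Qf_m$ with polynomials $f_m$.
Let $R_m$ be the partial sum projections of this basis, with $R_0:=0$, and let $C:=\sup_m\|R_m\|$.

Define a linear, possibly unbounded, map $\sigma$ on $\spn\{y_m\}$ by $\sigma y_m:=f_m$, so that $Q\sigma y=y$.
On the finite-dimensional space $X_m:=\spn\{y_1,\dots,y_m\}$ the operators $(I-S_k)\sigma$ are bounded uniformly in $k$.
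Applying (\ref{limsup}) on a fine finite net of the unit sphere of $X_m$, we find $\bar k_m$ such that
\begin{equation}\label{lift}
\|(I-S_k)\sigma y\|\le31\|y\|_X,\qquad y\in X_m,\quad k\ge\bar k_m.
\end{equation}

Let $k_m$ be as in the lemma, and put $e_m:=f_m-S_{k_m}f_m$. Then $Qe_m=y_m$.
Hence $e_m\ne0$, and the $\psi_k$ and $e_m$ together span a dense subspace of $C(K)$.
An initial segment of the merged sequence consists of $\psi_1,\dots,\psi_k$ and $e_1,\dots,e_m$,
where $k_m\le k\le k_{m+1}$. Here $k_0:=1$, and $k_{m+1}:=\infty$ if $\dim X=m$.
For such $k$ and $m$ consider
$$
T:=S_k+(I-S_k)\sigma R_mQ.
$$
By Theorem~\ref{thm:Newton} and (\ref{lift}), $\|T\|\le29+31C$.
We have $T\psi_i=S_k\psi_i$, which equals $\psi_i$ for $i\le k$ and $0$ for $i>k$.
If $i>m$, then $R_my_i=0$, and $S_ke_i=0$ because $k\le k_i$. Hence $Te_i=0$.
If $i\le m$, then $k\ge k_i$ and
$$
Te_i=(S_kf_i-S_{k_i}f_i)+(f_i-S_kf_i)=e_i.
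$$
Thus $T$ fixes the initial segment and annihilates all later elements.
By Lemma~\ref{lem:Banach}(a), the merged sequence is a Schauder basis of $C(K)$.
$\qed$

\end{document}
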